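\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\ep}{\epsilon}

\title{P\'osa's Conjecture for graphs of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conjecture of P\'osa from 1962 asserts that minimum degree $\frac23n$ forces the square of a hamiltonian cycle in a graph on $n$ vertices. Koml\'os, S\'ark\"ozy and Szemer\'edi confirmed it for sufficiently large $n$, and Ch\^au, DeBiasio and Kierstead for $n\ge2\times10^8$. We prove it for all $n$. The proof builds on two theorems of Fan and Kierstead and uses no regularity, probability or computer search.
\end{abstract}

\section{Introduction}

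A sequence $v_1\dots v_s$ of distinct vertices of a graph $G$ is a \emph{square path} if $v_iv_j\in E(G)$ whenever $0<|i-j|\le2$. It is a \emph{square cycle} if the same holds with indices read cyclically. The following problem dates from 1962.

\begin{conjecture}[P\'osa, see \cite{E}]
If $\delta(G)\ge\frac23|G|$, then $G$ has a hamiltonian square cycle.
\end{conjecture}

Fan and Kierstead proved an approximate version \cite{FK1} and the version for paths \cite{FK2}. Two of their results are the only ones that we use without proof. The first is their connecting lemma, which we quote from \cite[Section 2.1]{CDK}.

\begin{thm}[Fan and Kierstead \cite{FK1}]\label{FK1}
If $\delta(F)>\frac23|F|$, then for any two disjoint ordered edges $v_1v_2$ and $v_3v_4$, the graph $F$ has a square path $v_1v_2\dots v_3v_4$.
\end{thm}

\begin{thm}[Fan and Kierstead \cite{FK3}]\label{FK3}
If $\delta(G)\ge\frac23|G|$ and $c$ is the maximum length of a square cycle in $G$, then $c=|G|$ or $\frac12|G|\le c\le\frac23|G|$.
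\end{thm}

Koml\'os, S\'ark\"ozy and Szemer\'edi \cite{KSS} settled the conjecture for large graphs with the Regularity and Blow-up Lemmas. Kierstead and Quintana \cite{KQ} settled it for graphs with a maximal clique of order four. Levitt, S\'ark\"ozy and Szemer\'edi \cite{LSS} removed the need for regularity. To our knowledge, the best bound on the order has been the following.

\begin{thm}[Ch\^au, DeBiasio and Kierstead \cite{CDK}]
P\'osa's Conjecture holds when $|G|\ge2\times10^8$.
\end{thm}

Here we remove the restriction on the order. As in \cite{CDK}, we reduce to orders divisible by three and let Theorem~\ref{FK3} do the work of an absorbing lemma. From \cite{FK1,FK2,FK3} we take optimal cycles, and the idea of bounding the degree of an outside edge by considering where it can be attached. In place of a reservoir we use the vertices missed by an optimal cycle, together with a few consecutive vertices of the cycle itself.

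\subsubsection*{Notation}

We write $|G|$ for the order of $G$ and $\|A,B\|$ for the number of edges between $A$ and $B$. An edge is identified with its set of ends, so $G-e$ is obtained by deleting two vertices. A function $f$ on vertices is extended to edges by $f(xy):=f(x)+f(y)$. Intervals consist of integers.

\section{Main theorem and proof strategy}

\begin{thm}\label{main}
Every graph $G$ on $n\ge3$ vertices with $\delta(G)\ge\frac23n$ has a hamiltonian square cycle.
\end{thm}

Suppose $G$ is a counterexample. Then $n\ge7$, as otherwise $G$ is complete or contains a spanning $K_{2,2,2}$. If $n=3k+r$ with $r\in\{1,2\}$, then deleting $r$ vertices leaves minimum degree at least $2k$. Since $3k>\frac23n$, Theorem~\ref{FK3} shows that the smaller graph is also a counterexample. So we assume $n=3k$ with $k\ge3$.

Fix an \emph{optimal} square cycle $C=u_1\dots u_c$. This means that $C$ is as long as possible; subject to this, it has as many indices $i$ with $u_iu_{i+3}\in E(G)$ (\emph{$3$-chords}) as possible; and subject to both, it has as many with $u_iu_{i+4}\in E(G)$ (\emph{$4$-chords}) as possible. Positions on $C$ are integers read modulo $c$, and we shift or reflect them freely. Put $D:=G-C$ and $m:=|D|$. By Theorem~\ref{FK3} there is an integer $t$ with $0\le t\le k/2$ and
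\[
c=2k-t,\qquad m=k+t,\qquad 3t\le m\le c\le2m,\qquad c\ge5.
\]

\begin{defn}
Two disjoint edges of a graph are \emph{$\ell$-linked} if, however each is ordered, the graph has a square path on at least $\ell$ vertices that starts with one and ends with the other. Unless we say otherwise, the graph is $D$.
\end{defn}

The proof has three parts. In Section~\ref{sec:link} we show that edges of $D$ are $\frac c2$-linked, in the sense of Lemma~\ref{link}. In Section~\ref{sec:ports} we show how to attach such a long path to $C$ while discarding less than half of $C$. In Sections~\ref{sec:wide} and \ref{sec:narrow} we find a place to do so, contradicting the choice of $C$.

\subsection{The Connecting Lemma}

For a vertex $v$ of a graph $F$, let $\nu_F(v):=|F|-d_F(v)$ and $\psi_F(v):=|F|-3\nu_F(v)$. Thus $\nu_F(v)$ counts $v$ and its nonneighbors, $\psi_F(v)\equiv|F|\pmod3$, and Theorem~\ref{FK1} applies when $\psi_F\ge1$. Deleting a vertex lowers $\psi_F$ by $1$ at its neighbors and raises it by $2$ at its nonneighbors. Also,
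\begin{equation}\label{common}
\text{the ends of an edge $e$ have at least $\tfrac13(|F|+\psi_F(e))$ common neighbors.}
\end{equation}

\begin{lem}[Connecting Lemma]\label{connect}
Let $F$ be a graph with $\psi_F(v)\ge-1$ for all vertices $v$.

\textup{(a)} If $\psi_F(e)\ge\beta\ge2$ for all edges $e$, then any two disjoint edges are $(\frac\beta2+3)$-linked in $F$. If also $\beta\ge3$ and $|F|>\frac\beta2+3$, then they are $\ell$-linked for some integer $\ell>\frac\beta2+3$.

\textup{(b)} If $|F|\equiv2\pmod3$ and at most one vertex has $\psi_F=-1$, then any two disjoint edges are $4$-linked in $F$.
\end{lem}

\begin{proof}
Let the ordered edges be $v_1v_2$ and $v_3v_4$. Let $Z$ be the set of common neighbors of $v_1,v_2$ other than $v_3,v_4$. To \emph{advance} is to choose $z\in Z$, connect $v_2z$ to $v_3v_4$ in $F-v_1$, and prepend $v_1$.

(a) We use induction on $|F|$. We may assume $\beta=\min_e\psi_F(e)$, so $\beta\equiv2|F|\pmod3$. If $\beta=2$, then $\psi_F\ge1$ and Theorem~\ref{FK1} applies. So let $\beta\ge3$. Then $Z\ne\emptyset$ by \eqref{common}.

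Suppose $\psi_F(x)\le0$ for some $x$. Its neighbors have $\psi_F\ge\beta$. Hence $\psi_{F-x}$ is at least $1$ on vertices and at least $\beta+1$ on edges. If $x\notin\{v_2,v_3\}$, we finish by induction in $F-x$, advancing if $x$ is $v_1$ (or, symmetrically, $v_4$). So let $x=v_2$, and pick $z\in Z$. If $v_2,z$ have a common neighbor outside $\{v_1,v_3,v_4\}$, advance twice to obtain at least $2+\frac{\beta-1}2+3$ vertices. Otherwise \eqref{common} forces $|F|=6$ and $\beta=3$, since $F$ is not complete. Then $v_1v_2zv_3v_4$ is a square path, and it is long enough.

Now suppose $\psi_F\ge1$, so $\beta\ge4$. Advancing proves everything except the second assertion for $\beta=4$. In that case $|F|=3\mu+2$, where $\mu\ge2$ and $\nu_F\le\mu$. Assume that no connecting path has six or more vertices. Then advancing shows that each $z\in Z$ is adjacent to $v_3$ and $v_4$, and so $Z$ is independent. By \eqref{common}, $|Z|=\mu$. Thus $Z$ is completely joined to $F-Z$, and each vertex in the set $U$ of the remaining $2\mu-2$ vertices is nonadjacent to exactly one of $v_1,v_2$, with $\mu-1$ vertices of each kind. By symmetry the same holds for $v_3,v_4$. Pick $p\in U$ nonadjacent to $v_1$. It has at least $\mu$ neighbors in $U$, so one of them, $q$, is nonadjacent to $v_4$. For distinct $z,z'\in Z$, the square path $v_1v_2zpqz'v_3v_4$ gives a contradiction.

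(b) We may assume that exactly one vertex $x$ has $\psi_F(x)=-1$. Then $|F|\ge8$, so $\nu_F(x)\ge3$. Choose $s\notin\{v_2,v_3\}$ equal or nonadjacent to $x$. Apply Theorem~\ref{FK1} to $F-s$, advancing if $s$ is $v_1$ or $v_4$; this is possible by \eqref{common}.
\end{proof}

\subsection{Optimal cycles}

Write $\nu:=\nu_D$ and $\psi:=\psi_D$. The \emph{column} $N_i$ is the set of neighbors of $u_i$ in $D$. Let $w_i:=|N_i|$, and let $h_i$ be the number of nonneighbors of $u_i$ in $C-u_i$. The \emph{word} of $x\in D$ is the cyclic sequence $\omega_x(i):=\|x,u_i\|$. Thus the word $\omega_e$ of an edge has letters $0,1,2$. A \emph{double} of $x$ is a pair of consecutive positions at which its word reads $11$. Let $\sigma_1(x)$ and $\sigma_0(x)$ count the occurrences of $11$ and $00$, respectively. For a vertex $x$ and an edge $e$ of $D$ put
\[
\phi(x):=2c-3\|x,C\|,\qquad \ep(e):=\|e,C\|-c,\qquad\text{so that}\quad\phi(e)=c-3\ep(e).
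\]
Note that $\phi(x)\equiv m\pmod3$. The condition $\delta(G)\ge2k$ gives
\begin{gather}
\psi(x)\ge\phi(x),\qquad \nu(e)\le t+\ep(e),\label{deg}\\
2\nu(x)+\sigma_0(x)\le t+\sigma_1(x),\label{doubles}\\
0\le h_i\le w_i-t-1.\label{col}
\end{gather}
Each $0$ in the word of $x$ contributes $2$ to $\phi(x)$, and each $1$ contributes $-1$. Cut the word after every $0$ into \emph{pieces}. The next lemma is essentially due to Fan and Kierstead \cite{FK1,FK2}. We give the argument because we need the paths
\[
P_0:=u_{-1}u_0,\qquad P_i:=P_{i-1}u_{3i-1}u_{3i-2}u_{3i}.
\]

\begin{lem}\label{words}
Let $x\in D$.

\textup{(a)} The word of $x$ does not contain $1111$. So the possible pieces are $1110$, $110$, $10$, $0$, contributing $-1,0,1,2$ to $\phi(x)$.

\textup{(b)} Suppose $r\ge1$, $3r+3\le c$, and the word reads $111(011)^r$ on $[-1,3r+1]$. Then $x\notin N_{3r+2}$, and $P_i$ is a square path for every $i\le r$ with $x\in N_{3i+3}$.

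\textup{(c)} Between any two distinct pieces $1110$ there is a piece $10$ or $0$. Hence $\phi(x)\ge-1$, and every segment of $C$ contributes at least $-3$ to $\phi(x)$.
\end{lem}

\begin{proof}
If (a) fails, then $x$ can be inserted into $C$. In (b), part (a) gives $3r+4\le c$. Let $1\le i\le r$, and assume inductively that $P_{i-1}$ is a square path. Its last two vertices are neighbors of $x$. So $u_{3i-1}u_{3i+2}\notin E(G)$, as otherwise
\[
P_{i-1}\,x\,u_{3i-2}u_{3i}u_{3i-1}u_{3i+1}u_{3i+2}
\]
lengthens $C$. Now compare $C$ with the square cycle in which $x$ replaces $u_{3i-1}$. If $i=1$, counting $3$-chords gives $u_{-1}u_2\in E(G)$ and $x\notin N_5$. If $i\ge2$, then $u_{3i-1}$ is in no $3$-chord, so $x\notin N_{3i+2}$. If moreover $x\in N_{3i+3}$, counting $4$-chords gives $u_{3i-5}u_{3i-1}\in E(G)$. This proves (b), and with it the first statement of (c).

Consequently any string of consecutive distinct pieces contributes at least $-1$. A proper segment of least contribution becomes such a string when the next $0$ is appended, so it contributes at least $-3$.
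\end{proof}

In particular $\psi\ge-1$, that is, $\nu\le\frac13(m+1)$.

\subsection{Entries and exits}

A square path $x_1\dots x_q$ in $D$, with $q\ge2$, \emph{fits between $i$ and $j$} if $u_{i-1}u_ix_1x_2$ and $x_{q-1}x_qu_ju_{j+1}$ are square paths. Since $C$ is longest,
\begin{equation}\label{fit}
\text{if a path on $q$ vertices fits between $i$ and $j$, where $0<j-i<c$, then $j-i>q$.}
\end{equation}
An edge $e$ of $D$ has an \emph{entry} at $i$ if $\omega_e(i)=2$ and $\omega_e(i-1)\ge1$. It has an \emph{exit} at $i$ if $\omega_e(i)=2$ and $\omega_e(i+1)\ge1$. By \eqref{fit}, if $e$ and $f$ are $\ell$-linked and $0<j-i<c$, then
\begin{equation}\label{gap}
\text{an entry of $e$ at $i$ and an exit of $f$ at $j$ force $j-i>\ell$.}
\end{equation}
By \eqref{fit} and Lemma~\ref{words}(a),
\begin{equation}\label{adj}
\text{no edge has an entry at $i$ and an exit at $i+1$.}
\end{equation}

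\begin{defn}
A \emph{span} of $e$ is an interval $[a,b]$, $a<b$, on which its word reads $21\dots12$, possibly with no $1$. A \emph{junction} is a position where a span ends and a span starts. An edge is \emph{wide} if, modulo $c$, it has two disjoint spans or two different junctions.
\end{defn}

A span starts with an exit and ends with an entry. Every $2$ that does not start a span is followed by a $0$ before the next $2$. Since $\ep(e)$ is the number of $2$'s minus the number of $0$'s, $e$ has at least $\ep(e)$ spans. So an edge with $\ep\ge3$ is wide, and an edge with $\ep=2$ is wide or has a junction.

\begin{lem}\label{cut}
Let $p\le s<p'$, and suppose that $e$ has no exit in $[p,s]$ and no entry in $[s+1,p']$. Then $\sum_{i=p}^{p'}(\omega_e(i)-1)\le1$, with equality only if $\{\omega_e(s),\omega_e(s+1)\}=\{0,2\}$.
\end{lem}

\begin{proof}
Match each $2$ in $[p,s]$ to the $0$ after it, and each $2$ in $[s+1,p']$ to the $0$ before it. At most one $0$ is used twice, and only in the stated situation.
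\end{proof}

\begin{lem}[Linking Lemma]\label{link}
We have $m\ge4$, and one of the following holds.

\textup{(i)} Any two disjoint edges of $D$ are $\frac c2$-linked.

\textup{(ii)} $c\ge9$, and some edge $e$ with $\ep(e)\ge3$ and $\psi_{D-e}\ge-1$ is $\frac c2$-linked to every edge of $D-e$.
\end{lem}

\section{Proof of the Linking Lemma}\label{sec:link}

Theorem~\ref{FK1} can fail to apply to $D$ only because of vertices with $\phi\in\{-1,0\}$. We study these first.

\begin{lem}\label{rigid}
Let $xy\in E(D)$ with $\phi(x)=-1$. Then $\phi(y)\ge2$. If $\phi(y)=2$, there is a position $p$ with the following property. Whenever $g$ is an edge of $D-xy$ and $x,y$ have a common neighbor in $D-g$, we have $\ep(g)\le1$, with equality only if $\omega_g(p)=1$.
\end{lem}

\begin{proof}
By Lemma~\ref{words}, $c=3r+4$, and we may assume that the word of $x$ is $111(011)^r0$ on $[-1,c-2]$. This word is invariant under $i\mapsto-i$, and $P_0,\dots,P_r$ are square paths.

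Suppose the word of $y$ has $111$ centered at $i\not\equiv0$. After reflecting, $i=3j+1$ or $i=3j+2$ with $0\le j\le r$. Then $P_j\,x\,y\,u_{3j+1}u_{3j+2}$ or $P_j\,x\,u_{3j+1}\,y\,u_{3j+2}u_{3j+3}$, respectively, lengthens $C$. If $y$ has $111$ centered at $0$, then $y\notin N_2$, and $y\notin N_3$ because $yx$ does not fit between $1$ and $3$. Likewise $y\notin N_{-2}\cup N_{-3}$, so $\phi(y)\ge3$. If $y$ has no $111$, then $\phi(y)\ge0$. As $\phi(y)\equiv-1\pmod3$, the first assertion follows.

Let $\phi(y)=2$. Then the word of $y$ has no $111$, and hence none of $000$, $0100$, $0010$. Since $\psi_{D-x}\ge1$, Theorem~\ref{FK1} gives a square path $xy\dots g$ on at least five vertices for each ordering of $g$. If $0\le i\le c-2$ and $x\in N_i$, then $u_{-1},\dots,u_i$ can be ordered as a square path that starts with $u_{-1}u_0$ and ends with two neighbors of $x$, the last being $u_i$: use $P_{i/3}$ or the order of $C$. Therefore
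\[
\text{if $0\le i<j\le\min\{i+5,c-1\}$ and $x,y\in N_i$, then $g$ has no exit at $j$.}
\]
On five consecutive positions in $[0,c-2]$, the word of $x$ reads $11011$, $10110$ or $01101$. By the patterns excluded for $y$, one of these columns contains both $x$ and $y$. So $g$ has no exit in $[5,c-1]$, and by symmetry no entry in $[1,c-5]$. After reflecting we may assume $y\in N_0\cup N_1$. Then $g$ has no exit in $[2,4]$ either. Thus every span of $g$ contains $p:=2$ in its interior, and there is at most one span.
\end{proof}

\begin{lem}\label{triangle}
$D$ has no triangle $T$ all of whose vertices have $\phi=0$.
\end{lem}

\begin{proof}
Suppose it does. Then $c\ge6$. By Lemma~\ref{words}, each of the three words avoids $00$, and its pieces $10$ and $1110$ alternate when the pieces $110$ are ignored. In particular it avoids $01010$. We use \eqref{fit} repeatedly.

Suppose first that some column misses two vertices $x,y$ of $T=xyz$. If $\omega_{xy}(i)=0$, then $x,y\in N_{i-1}\cap N_{i+1}$, and each of $x,y$ lies in $N_{i-2}\cup N_{i+2}$. Neither $xy$ nor $yx$ fits between $i-1$ and $i+1$, so $\omega_{xy}$ reads $22020$ or $02022$ on $[i-2,i+2]$. Applying this twice, we may assume that it reads $2202022$ on $[-2,4]$. Also $\omega_{xy}(5)\ne0$, since $22020$ on $[3,7]$ would violate alternation. Likewise $\omega_{xy}(-3)\ne0$. So $xy$ has entries at $-2,-1$ and exits at $3,4$. A double of $z$ at $\{0,1\}$ or $\{2,3\}$ would let an ordering of $T$ fit between $1$ and $3$, or between $3$ and $4$. By symmetry $z$ has no double in $[-1,3]$, so its word reads $10101$ there. Now $u_{-2}u_{-1}\,x\,z\,u_1\,y\,u_3u_4$ lengthens $C$.

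Thus every column misses exactly one vertex of $T$, because $\|T,C\|=2c$. Any four consecutive columns miss each vertex at least once. So consecutive columns miss different vertices, since otherwise the other two vertices would fit between them. Hence we may assume that $N_0,N_1,N_2$ miss $x,y,z$, respectively. Since $zxy$ does not fit between $1$ and $2$, the column $N_3$ misses $y$. By symmetry so does $N_{-1}$. Then $zyx$ fits between $0$ and $2$, a contradiction.
\end{proof}

The Connecting Lemma turns large values of $\phi$ into long paths. The next lemma turns long paths into large values of $\phi$.

\begin{lem}\label{two}
Let $\ell\ge4$ be an integer, and let $e,f$ be $\ell$-linked edges with $\ep(e),\ep(f)\ge3$ and $\phi(e),\phi(f)\le2\ell-6$. Then $\ell\ge5$ and $\phi(e)=\phi(f)=2\ell-6$.
\end{lem}

\begin{proof}
Regard the words as periodic sequences on $\mathbb Z$. Each has at least three spans per period. So $\ell<c$, and \eqref{gap} holds for all $j>i$.

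Suppose a span or junction $I$ of $e$ meets at most one span of $f$. Let $S$ consist of the positions strictly between the last span of $f$ wholly before $I$ and the first wholly after $I$. Then $2\ell+1\le|S|<c$ by \eqref{gap}. As $S$ contains at most one span of $f$ and is flanked by $2$'s, $\omega_f$ has at least as many $0$'s as $2$'s on $S$. So $S$ contributes at least $|S|$ to $\phi(f)$, and Lemma~\ref{words}(c) gives $\phi(f)\ge2\ell-5$, a contradiction. The same holds with $e$ and $f$ exchanged.

Hence $e$ and $f$ have the same junctions, and each span of one contains the start of a span of the other. By \eqref{gap}, the ends $b<b'$ of consecutive spans of one edge therefore satisfy $b'-b\ge\ell+1$, unless $b$ is a junction. If there were no junctions and $e$ had $s\ge3$ spans per period, then $\phi(e)\ge c-3s\ge s(\ell-2)>2\ell-6$. So junctions exist.

Let $p<p'$ be consecutive junctions. Let $e$ and $f$ have $r$ and $r'$ spans in $[p,p']$, where by symmetry $r\ge r'$. Call $2(p'-p)-3(r+r')$ the \emph{value} of $[p,p']$. The values in one period sum to at most $\phi(e)+\phi(f)\le4\ell-12$. If $r=1$, the value is at least $2\ell-4$. If $r\ge2$, let $b_1<\dots<b_r=p'$ be the ends of the spans of $e$. Then
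\[
p'-p\ge(r-1)(\ell+1)+1.
\]
If equality holds, then $b_1=p+1$, and spans of $f$ in $[p,p']$ can start only at $p,b_2,\dots,b_{r-1}$, so $r'<r$. Thus the value is at least $2(r-1)(\ell-2)-2$, with equality only if $r'=r$ and $p'-p=(r-1)(\ell+1)+2$.

For $r\ge3$ this bound is at least $4\ell-10$, which is too large. So there are at least two junctions per period, and every value is at least $2\ell-6$. It follows that there are exactly two, that each interval has $r=r'=2$ and $p'-p=\ell+3$, and that $\phi(e)=\phi(f)=2\ell-6$.

Finally let $\ell=4$, so $c=14$ and $p'=p+7$. By \eqref{gap}, the spans starting at $p$ end by $p+2$, and those ending at $p'$ start at $p+5$ or later. By \eqref{gap} again, they end at $p+1$ and start at $p+6$. So $\omega_e=2220{*}{*}0\,2220{*}{*}0$. Since $\|e,C\|=18$, one starred pair has sum at least $3$. Then an end of $e$ has $1110110111$ in its word, contradicting Lemma~\ref{words}(c).
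\end{proof}

\begin{proof}[Proof of Lemma~\ref{link}]
If $m=3$, then $D$ is a triangle excluded by Lemma~\ref{triangle}. If $D$ is complete, then (i) holds. So assume that $D$ is not complete, whence $m\ge5$.

Let $m=5$. Nonadjacent vertices $x,x'$ have $\phi=-1$. By Lemma~\ref{rigid}, the other vertices $z_1,z_2,z_3$ have $\phi=2$ and $\nu=1$. Applied to $xz_1$ and $g=x'z_2$, that lemma gives $\ep(g)\le1$. But $\ep(g)=\frac13(c-1)\ge2$.

Let $m=6$. The nonedges form a matching whose ends have $\phi=0$. By Lemma~\ref{triangle}, two vertices $z,z'$ have $\nu=1$, so disjoint edges of $D-z-z'$ are $6$-linked. If there are two nonedges, then two such edges have $\phi=0$. This contradicts \eqref{gap} if $c=6$, and Lemma~\ref{two} if $c\ge9$. So there is one nonedge, and two such edges have $\phi\le3$. Lemma~\ref{two} excludes $c=12$. Thus $c\le9$, and Lemma~\ref{connect}(a) with $\beta=3$ gives (i).

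Now let $m\ge7$, so $c\ge8$. Choose $e=xy$ with $\phi(e)$ minimum. If $\phi(e)\ge c-6$, then Lemma~\ref{connect}(a) gives (i). So assume $\ep(e)\ge3$. By Lemma~\ref{rigid}, $0\le\phi(e)\le c-9$. Lemmas~\ref{connect}(a) and \ref{two} show that
\begin{equation}\label{unique}
\text{if $\phi(e)\ge2$, then no two disjoint edges both have $\phi=\phi(e)$.}
\end{equation}
Put $F:=D-e$ and $\beta:=\min\{\phi(g):g\in E(F)\}$. A common neighbor $v$ of $x,y$ has $\phi(v)\ge\max\{\phi(x),\phi(y)\}$, so $\phi(v)\ge1$ by Lemmas~\ref{rigid} and \ref{triangle}. Hence $\psi_F\ge-1$. By \eqref{common}, there are at least three such $v$.

If $\phi(e)=1$, then Lemma~\ref{rigid} applies to every edge of $F$, so $\beta\ge c-3\ge7$. In this case $t\ge2$. For otherwise \eqref{deg} shows that $F$ is complete and all its edges have $\ep=1$, whereas the three edges of a triangle cannot all have the letter $1$ at the same position.

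Let $\ell:=\max\{6,\lceil\beta/2\rceil+3\}$. We claim that disjoint edges of $F$ are $(\ell-2)$-linked in $F$. If $\beta\ge6$, apply Lemma~\ref{connect}(a) with $\beta-4$. For $\beta\le5$ we consider $m$ modulo $3$.
\begin{itemize}
\item If $m\equiv0$, then $\psi_F\ge1$ and Theorem~\ref{FK1} applies.
\item If $m\equiv1$, a vertex $v$ with $\psi_F(v)=-1$ is a common neighbor of $x,y$ with $\phi(v)=\phi(x)=\phi(y)=1$. By \eqref{unique} there is at most one, so Lemma~\ref{connect}(b) applies.
\item If $m\equiv2$, then $\phi(e)=\beta=4$, contradicting \eqref{unique}.
\end{itemize}

Take any $g\in E(F)$ and either ordering $xy$ of $e$. Choose a common neighbor $z\notin g$ of $x,y$. By \eqref{common}, $y$ and $z$ have at least three common neighbors. If one of them, $z'$, is outside $g\cup\{x\}$, the claim gives a square path $xyzz'\dots g$ on at least $\ell$ vertices. Otherwise $(m,\phi(yz))$ is $(7,2)$ or $(8,1)$. In the first case $y$ and $z$ have distinct nonneighbors, which form another edge with $\phi=2$, contradicting \eqref{unique}. In the second case $\phi(e)=1$, so $t=2$ and $c=10$, and $xyz$ followed by $g$ is a square path on $\frac c2$ vertices.

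So either (ii) holds with $c=10$, or $e$ is $\ell$-linked to every edge of $F$. In the latter case, $\beta\le c-9$ would give $\phi(e)=\beta\ge6$ by Lemma~\ref{two}, contradicting \eqref{unique}. Hence $\beta\ge c-6$ and $\ell\ge\frac c2$, so (ii) holds.
\end{proof}

\section{Attaching paths to the cycle}\label{sec:ports}

Our first method attaches a path at a double. The \emph{right pool} of $\{i,i+1\}$ is $N_{i+1}$ if $w_{i+1}>t+1$, and $N_i\cup N_{i+1}$ otherwise. The \emph{left pool} is defined symmetrically. The \emph{right} (\emph{left}) \emph{partners} of $x$ at one of its doubles are its neighbors in the right (left) pool. Call $\{i,i+1\}$ \emph{degenerate} if $N_i=N_{i+1}$ and $w_i=t+1$. By \eqref{col}, on each side of a double,
\begin{equation}\label{partners}
\text{$x$ has at least $t+2-\nu(x)$ partners, or $t+1-\nu(x)$ if the double is degenerate.}
\end{equation}

If $w_{i+1}=t+1$, then $h_{i+1}=0$, so a segment of $C$ ending in $u_iu_{i+1}$ remains a square path when these two vertices are interchanged. Thus for every right partner $y$, the segment can be continued by $xy$. The same holds on the left, and at both ends at once if the segment has at least four vertices.

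Consider two disjoint arcs of $C$, each a double, span or junction, and not both junctions. One of the two gaps between them has at most $\frac12(c-3)$ vertices. Fix such a gap and call it the \emph{short side}. Deleting it leaves at least four vertices of $C$. An edge \emph{faces} the short side from its span or junction, and $xy$ faces it from a double of $x$ if $y$ is a partner on that side. Since $C$ is longest,
\begin{equation}\label{short}
\text{edges facing the short side from its two ends are not $\tfrac c2$-linked.}
\end{equation}

Our second method needs no doubles. It uses the edges $u_1u_3$ and $u_2u_4$ as connectors.

\begin{lem}[Attaching Lemma]\label{port}
Suppose $w_1+w_2+w_3+w_4\le2m+t-1$, and the words of $x$ and $x'$ read $1010$ and $0101$ on $[1,4]$. Then there is $(i,j)\in\{1,3\}\times\{2,4\}$ such that no edges $xy\subseteq N_i$ and $x'y'\subseteq N_j$ are $\frac{c-1}2$-linked. If $w_1=t+1$, we may take $(i,j)\ne(1,4)$.
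\end{lem}

\begin{proof}
Suppose not. It suffices to attach one of the resulting paths $xy\dots y'x'$ while discarding fewer than $\frac{c-1}2$ vertices of $C$. Put $h:=h_1+h_3$ and $h':=h_2+h_4$. By \eqref{col}, $h+h'\le c-5$.

\smallskip\noindent\textbf{Case 1:} $h,h'\le c-6$. Define the word, entries, exits and spans of $u_1u_3$ on the path $u_5\dots u_c$ as for edges of $D$. This word has at least $c-4-h\ge2$ more $2$'s than $0$'s, so it has a span. Thus its first exit $a$ precedes its last entry $b$. Every $2$ before $a$ is followed by a $0$, and every $2$ after $b$ is preceded by a $0$. Hence $(a-5)+(c-b)\le h$. Define $a',b'$ in the same way for $u_2u_4$. Then one of $(a-5)+(c-b')$ and $(a'-5)+(c-b)$ is at most $\frac12(c-5)$. In the first case use the square cycle
\[
u_a\dots u_{b'}\,\{u_2u_4\}\,x'y'\dots yx\,\{u_1u_3\}.
\]
Here the pairs in braces are ordered to suit the entry and the exit, and $y,y'$ are then chosen in the columns of the vertices next to $x,x'$. If $w_1=t+1$, then $h_1=0$, so we can place $u_3$ next to $x$. In the second case exchange the roles of the two pairs.

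\smallskip\noindent\textbf{Case 2:} Not Case 1. We shall use only $(i,j)=(1,2)$ and $(3,4)$, so by symmetry we may assume $h_2=h_4=0$. Since $\|x',C\|\ge k-t+1\ge3$, there are a first position $a$ and a last position $b$ in $[5,c]$ whose columns contain $x'$. Both
\[
u_a\dots u_c\,u_2u_1u_3\,xy\dots y'x'\,u_4\qquad\text{and}\qquad
u_5\dots u_b\,u_2\,x'y'\dots yx\,u_1u_3u_4
\]
are square cycles for suitable $y,y'$. They discard disjoint sets of nonneighbors of $x'$, so one of them discards at most $\frac12(k-1)$ vertices.
\end{proof}

Sometimes nothing need be discarded. If $h_0=h_2=0$, then linked edges $g\subseteq N_1\cap N_3$ and $e\subseteq N_2\cap N_4$ lengthen $C$ by way of
\begin{equation}\label{free}
u_{-1}u_0\,u_1u_3\,g\dots e\,u_2u_4\,u_5u_6.
\end{equation}

\begin{lem}\label{nodouble}
Let $X\subseteq V(D)$ with $|X|\le2$, and suppose that any two disjoint edges of $D-X$ are $\frac{c-1}2$-linked. If $t=|X|=2$, suppose also that $X$ is an edge that is $4$-linked to every edge of $D-X$. Then some vertex of $D-X$ has a double.
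\end{lem}

\begin{proof}
Suppose not. By \eqref{doubles}, $2\nu(v)+\sigma_0(v)\le t$ for $v\notin X$, so $t\ge2$. By Lemma~\ref{words}(a), any four consecutive columns have total size at most $2m+|X|$.

Let $t\ge3$. Since $m\le c$, we may assume by averaging that at most $t-2$ vertices of $D-X$ lie outside $N_2\cup N_3$. Each of $N_1\setminus X$ and $N_4\setminus X$ has at least $t-1$ vertices. So there are $x,x'\notin X$ with words $1010$ and $0101$ on $[1,4]$. Each has at least $t-1-\lfloor t/2\rfloor\ge1$ neighbors outside $X$ in each of its columns, and $x$ has two in $N_1\setminus X$ if $w_1>t+1$. Consecutive columns are disjoint outside $X$, so we can choose disjoint edges that contradict Lemma~\ref{port}.

Let $t=2$. Then every vertex of $D-X$ has $\nu=1$ and an alternating word. Suppose each of the two alternating words occurs at least twice. As $\|X,C\|\le\frac13(4c+2)<\frac32c$, some four consecutive columns have total size at most $2m+1$, and again we contradict Lemma~\ref{port}. Otherwise, by \eqref{col}, $|X|=2$ and every second column consists of $X$ and one more vertex. Then \eqref{free} applies with $e=X$.
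\end{proof}

\section{Wide case}\label{sec:wide}

In this section we show that $D$ has no wide edge. Suppose otherwise, and put $\ell:=\lceil c/2\rceil$. By Lemma~\ref{link}, we can choose a wide edge $e=xy$ that is $\ell$-linked to every edge of $F:=D-e$, taking the edge from (ii) if (i) fails.

\begin{claim}\label{far}
There is a set $Z$ of four consecutive positions such that every edge $g$ of $F$ has $\ep(g)\le1$, with equality only if $\omega_g$ reads $0202$ or $2020$ on $Z$.
\end{claim}

\begin{proof}
Suppose $e$ has spans $[0,b]$ and $[a',b']$ with $b<a'<b'<c$ and $b\le b'-a'$. Then $c\ge6$ by \eqref{adj}. Since $a'+(b+c-b')\le c$, we may assume after reflecting that $b+c-b'\le\frac c2$. By \eqref{gap}, $g$ has no exit in $[0,\ell+1]$ and no entry in $[\ell,c-1]$. If instead $e$ has junctions $0$ and $b$, with $0<b\le\frac c2$, then $g$ has no exit in $[1,\ell+1]$ and no entry in $[\ell,c]$. Apply Lemma~\ref{cut} to $[0,c-1]$ or $[1,c]$, respectively, with $s=\ell-1,\ell,\ell+1$.
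\end{proof}

Any two disjoint edges of $F$ are $\frac{c-1}2$-linked. This is clear under (i). Under (ii), Claim~\ref{far} gives $\psi_F(g)\ge c-7\ge2$ for all edges $g$, so Lemma~\ref{connect}(a) applies.

\smallskip\noindent\textbf{Case 1:} Some $v\in F$ has $\nu(v)\ge t$. Let $U$ consist of $v$ and its neighbors in $F$. Since $d_D(v)\ge3$, we have $|U|\ge2$. By \eqref{deg} and Claim~\ref{far}, $\nu(v)=t$, and after relabeling all vertices of $U$ have the word $0101$ on $Z=[0,3]$. As $|D-U|\le t+1$, \eqref{col} shows that each column $N_i$ disjoint from $U$ contains $e$ and has $h_i=0$. So if $N_4\cap U=\emptyset$, then \eqref{free} applies. Otherwise some edge $g\subseteq U$ has an exit at $3$, and $u_{-2}u_{-1}u_0u_2\,e\dots g\,u_3u_4$ lengthens $C$.

\smallskip\noindent\textbf{Case 2:} Every $v\in F$ has $\nu(v)\le t-1$. Then $t\ge2$ and $c\ge6$. Let $Q_v$ consist of $v$, its nonneighbors in $D$, and $x,y$. By \eqref{adj}, any double of $v$ is disjoint from some span or junction of $e$. By \eqref{short}, all its partners on the short side lie in $e$. So by \eqref{partners} the double is degenerate, $\nu(v)=t-1$, $v$ is adjacent to $x$ and $y$, and both columns of the double equal $Q_v$.

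By Lemma~\ref{nodouble}, some $v\in F$ has a double, say $\{0,1\}$. Let $W:=V(D)\setminus Q_v$, so $|W|=k-1$, and let $z\in W$. At every double of one of $v,z$, the word of the other reads $00$. On the other hand, $\nu(v)+\nu(z)\ge t$ and \eqref{doubles} give
\[
\sigma_0(v)+\sigma_0(z)\le\sigma_1(v)+\sigma_1(z).
\]
So every $00$ of one is at a double of the other. Hence the two words change letter at the same places, and they are complementary. As $z\in W$ was arbitrary, every column containing $v$ equals $Q_v$.

If the word of $v$ contained $00$, all vertices of $W$ would have a double there. Then a column of size $t+1$ would contain $W\cup e$, which is impossible since $k>t$. So $N_a=N_b=Q_v$ for some $a\in\{-2,-1\}$ and $b\in\{2,3\}$. Since $h_0=h_1=0$, we can lengthen $C$ using $u_{a-1}u_au_0\,x\,v\,y\,u_1u_bu_{b+1}$. This contradiction finishes the wide case.

\section{Non-wide case}\label{sec:narrow}

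Now $D$ has no wide edge. So every edge has $\ep\le2$ and $\nu\le t+2$, and any two disjoint edges are $\ell$-linked, where $\ell:=\lceil c/2\rceil$. Call $x\in D$ \emph{exceptional} if $\nu(x)>t$. Such a vertex has $\nu(x)=t+1$, and all its neighbors have $\nu=1$.

\begin{claim}\label{exc}
At most one vertex is exceptional. Consequently $t\ge1$, and if $t=1$ then $D$ is complete.
\end{claim}

\begin{proof}
Suppose $x,x'$ are exceptional. They have the same set $W$ of neighbors in $D-x-x'$, and $|W|\ge2$. Every edge between $\{x,x'\}$ and $W$ has $\ep=2$, and so has a junction. By \eqref{gap}, disjoint edges have the same junction. Fix distinct $z,z'\in W$, and let $0$ be the junction of $xz$ and $x'z'$. Then all these edges have junction $0$, except possibly $xz'$ and $x'z$. Of those two, one has an entry at $0$ and one has an exit at $0$. So by \eqref{gap} their common junction is $0$ too.

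Hence each of these edges has no exit in $[1,\ell]$ and no entry in $[\ell+1,c-1]$. By Lemma~\ref{cut}, its word reads $02$ or $20$ on $[\ell,\ell+1]$. The edges form a connected graph, so one of $N_\ell,N_{\ell+1}$ is disjoint from $W\cup\{x,x'\}$. That column has at most $t$ vertices, contradicting \eqref{col}.
\end{proof}

\begin{claim}\label{degen}
If $\{0,1\}$ is degenerate, then $t\ge3$, and no nonexceptional vertex has a double disjoint from $\{0,1\}$.
\end{claim}

\begin{proof}
Let $Q:=N_0=N_1$. A vertex of $Q$ with no neighbor in $Q$ is exceptional, so $Q$ contains an edge. Every edge in $Q$ has the span $[0,1]$.

Let $v\notin Q$. Since $d_D(v)\ge\frac13(2m-1)>t+1$, it has a neighbor $z\notin Q$. By \eqref{short}, $vz$ has no span, so $\nu(v)\le t-1$ by \eqref{deg}. If $v$ has a double, then each of its partners on the short side lies in every edge of $Q$. By \eqref{partners}, the double is then degenerate and its two partners form an edge of $Q$. This edge is wide, a contradiction. So $v$ has no double. As $\sigma_0(v)\ge1$, \eqref{doubles} gives $t\ge3$. It also follows that the columns of every degenerate pair equal $Q$. Since no edge is wide, no pair disjoint from $\{0,1\}$ is degenerate.

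Suppose a nonexceptional $x\in Q$ has a double disjoint from $\{0,1\}$. It has at least two partners on the short side, and each lies in every edge of $Q-x$. So either $Q-x$ has no edge, or it has exactly one and $\nu(x)=t$. Choose $p\in Q-x$ with no neighbor in $Q-x$, taking $p$ nonexceptional in the first case. Then $\nu(p)\ge t$. In the second case $p$ is not adjacent to $x$, because $2t>t+2$.

By \eqref{doubles}, $p$ has at least three doubles, so one is disjoint from $\{0,1\}$. In both cases \eqref{partners} gives $p$ a partner other than $x$ on the short side, and this partner is outside $Q$. By \eqref{short}, $Q-p$ has no edge. Then the $t-1\ge2$ vertices of $Q-p-x$ are exceptional, contradicting Claim~\ref{exc}.
\end{proof}

\begin{claim}\label{meet}
Doubles of distinct nonexceptional vertices intersect.
\end{claim}

\begin{proof}
Suppose $x$ and $x'$ have disjoint doubles $\{0,1\}$ and $\{j,j+1\}$, with short side $[2,j-1]$. Neither is degenerate, by Claim~\ref{degen}. By \eqref{partners} and \eqref{short}, the sets of partners of $x$ and $x'$ on the short side are $\{x',y\}$ and $\{x,y\}$ for some $y$, and $\nu(x)=\nu(x')=t$. As $xx'$ is an edge, $t\le2$.

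Let $t=2$, so no pair is degenerate. Let $p$ be the nonneighbor of $x'$. By \eqref{partners} and \eqref{short}, every double of $p$ meets every double of $x'$. By \eqref{doubles}, each of them has at least two doubles. Since $1111$ does not occur, they have the same two doubles and no others. Now \eqref{doubles} gives $\nu(p)=2$ and $\sigma_0(p)=\sigma_0(x')=0$, so $p$ and $x'$ have the same word. Thus $p$ is a right partner of $x$, and $p=y$. But $y$ is adjacent to $x'$.

Let $t=1$. Then $D$ is complete, disjoint edges are $m$-linked, $c=2m-3$ and $j\le m-1$. Since the path $xyx'$ does not lengthen $C$, we have $j\ge5$, so $m\ge6$. Both $N_1$ and $N_j$ lie in $T:=\{x,x',y\}$. So $T$ contains an edge with an entry at $1$ and an edge with an exit at $j$. Choose $z\in N_0-x$ and an edge $g$ disjoint from $T\cup\{z\}$. By \eqref{deg}, $g$ has a span $[a,b]$, and we may take $2\le a<b\le c$ since $\omega_g(1)=0$. By \eqref{gap}, $a\ge m+2$ and $b\le j+c-m-1<c$. Now the entry of $g$ at $b$ and the exit of $xz$ at $c$ contradict \eqref{gap}.
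\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
It remains to reach a contradiction in the non-wide case. Let $X$ be the set of exceptional vertices and $\eta:=|X|$. By Claim~\ref{exc}, $\eta\le\min\{1,t-1\}$.

Suppose some $v\notin X$ has two disjoint doubles. No double meets both, by Lemma~\ref{words}(a). So by Claim~\ref{meet}, no vertex outside $X\cup\{v\}$ has a double. If $t=2$, all those vertices have $\nu=1$, and hence $X=\emptyset$. Thus $X\cup\{v\}$ contradicts Lemma~\ref{nodouble}.

So the doubles of vertices in $D-X$ pairwise intersect, and we may assume that they all lie in $[-1,1]$. A vertex of $D-X$ with the double $\{0,1\}$ is not in $N_2$, so there are at most $m-t-1$ such vertices. The same holds for $\{-1,0\}$. Let $z_i$ be the number of vertices of $D-X$ outside $N_i\cup N_{i+1}$. An exceptional vertex has $t$ nonneighbors, so summing \eqref{doubles} over $D-X$ gives
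\[
\sum_{i=1}^cz_i\le2(m-t-1)+(m-\eta)(t-2)-2\eta t=
\begin{cases}mt-2t-2&\text{if }\eta=0,\\ (m-5)t&\text{if }\eta=1.\end{cases}
\]
Since $c\ge m\ge3t$ and $c\ge5$, this is less than $(c-4)(t+1-\eta)$, unless $\eta=0$, $t=2$ and $c=m=6$. In that case $N_2$ and $N_3$ partition $D$, so $z_2=0$. Hence in all cases some $i\in[2,c-3]$ has $z_i\le t-\eta$.

Relabel $[i-1,i+2]$ as $[1,4]$. No vertex of $D-X$ has a double in this interval, so
\[
w_1+w_2+w_3+w_4\le2m+\eta\le2m+t-1.
\]
Each of $N_1\setminus X$ and $N_4\setminus X$ has more than $t-\eta$ vertices. So there are $x,x'\notin X$ with words $1010$ and $0101$ on $[1,4]$.

Let $(i,j)$ be the pair given by Lemma~\ref{port}. As $\nu(x),\nu(x')\le t$, there are edges $xy\subseteq N_i$ and $x'y'\subseteq N_j$. Any two such edges intersect, so $y=y'$ is the only neighbor of $x$ in $N_i$. Thus $\nu(x)=t$ and $w_i=t+1$. By Lemma~\ref{port}, $(i,j)\ne(1,4)$, so $\{i,j\}$ is a double of $y$, and $y$ is exceptional. This gives both $t\ge2$ and $t=\nu(x)=1$, a contradiction.
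\end{proof}

\section{Conclusion}

P\'osa's Conjecture holds with no condition on the order. The step that replaces probabilistic arguments is the combination of Lemmas~\ref{connect} and \ref{two}. Their bounds match exactly, so the paths supplied by Theorem~\ref{FK1} can be lengthened until they compensate for half of the cycle, even in small graphs.

Seymour's conjecture, that $\delta(G)\ge\frac r{r+1}|G|$ forces the $r$th power of a hamiltonian cycle, is known for large graphs \cite{KSS2}. Our argument does not settle it for small graphs when $r\ge3$. Analogs of Theorems~\ref{FK1} and \ref{FK3} and of Lemma~\ref{words} for higher powers would be a natural first step.

\begin{thebibliography}{9}
\bibitem{CDK} P. Ch\^au, L. DeBiasio and H.A. Kierstead, P\'osa's conjecture for graphs of order at least $2\times10^8$, \emph{Random Structures Algorithms} 39 (2011), 507--525.
\bibitem{E} P. Erd\H{o}s, Problem 9, in \emph{Theory of Graphs and its Applications} (M. Fiedler, ed.), Prague, 1964, p.~159.
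\bibitem{FK1} G. Fan and H.A. Kierstead, The square of paths and cycles, \emph{J. Combin. Theory Ser. B} 63 (1995), 55--64.
\bibitem{FK2} G. Fan and H.A. Kierstead, Hamiltonian square-paths, \emph{J. Combin. Theory Ser. B} 67 (1996), 167--182.
\bibitem{FK3} G. Fan and H.A. Kierstead, Partitioning a graph into two square-cycles, \emph{J. Graph Theory} 23 (1996), 241--256.
\bibitem{KQ} H.A. Kierstead and J. Quintana, Square Hamiltonian cycles in graphs with maximal 4-cliques, \emph{Discrete Math.} 178 (1998), 81--92.
\bibitem{KSS} J. Koml\'os, G.N. S\'ark\"ozy and E. Szemer\'edi, On the square of a Hamiltonian cycle in dense graphs, \emph{Random Structures Algorithms} 9 (1996), 193--211.
\bibitem{KSS2} J. Koml\'os, G.N. S\'ark\"ozy and E. Szemer\'edi, Proof of the Seymour conjecture for large graphs, \emph{Ann. Comb.} 2 (1998), 43--60.
\bibitem{LSS} I. Levitt, G.N. S\'ark\"ozy and E. Szemer\'edi, How to avoid using the Regularity Lemma: P\'osa's conjecture revisited, \emph{Discrete Math.} 310 (2010), 630--641.
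\end{thebibliography}

\end{document}
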